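\documentclass[notitlepage]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\whp}{\textbf{whp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\title{Optimal packings of Hamilton cycles in the percolated hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q^d_p$ be the random graph in which every edge of the $d$-dimensional hypercube is present independently with probability $p$, and let $\delta$ be its minimum degree. We prove that, for any constant $\eps>0$ and any $p\le 1-\eps$, with high probability $Q^d_p$ contains $\lfloor\delta/2\rfloor$ edge-disjoint Hamilton cycles. In fact, this holds for all such $p$ at once in the random hypercube process. This establishes, in an exact form, a conjecture of Condon, Espuny D\'iaz, Gir\~ao, K\"uhn, and Osthus. We also answer their question on adversarial perturbations of $Q^d_p$.
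\end{abstract}

\section{Introduction}

The \emph{hypercube} $Q^d$ has vertex set $\{0,1\}^d$, two vertices being adjacent when their Hamming distance is one. Give each edge $f$ an independent uniform random variable $U_f\in[0,1]$, and let the \emph{percolated hypercube} $Q^d_p$ consist of the edges with $U_f\le p$. As $p$ grows from $0$ to $1$, the edges arrive in a uniformly random order; this is the \emph{random hypercube process}. We study how many edge-disjoint Hamilton cycles these graphs contain.

Say that a graph has a \emph{$k$-packing} if it contains $\lfloor k/2\rfloor$ Hamilton cycles and, when $k$ is odd, a perfect matching, all pairwise edge-disjoint. A graph $G$ can have a $k$-packing only if $k\le\delta(G)$. In the binomial random graph $G(n,p)$, this is typically the only obstruction. Bollob\'as and Frieze \cite{BF85} proved a hitting time result for every fixed $k$. Frieze and Krivelevich \cite{FK08} conjectured that, for every $p$, \whp\footnote{With high probability, that is, with probability tending to one as the size of the graph grows.} $G(n,p)$ contains $\lfloor\delta/2\rfloor$ edge-disjoint Hamilton cycles. Their conjecture was settled by the combined work of Knox, K\"uhn, and Osthus \cite{KKO15}, Krivelevich and Samotij \cite{KS12}, and K\"uhn and Osthus \cite{KO14}.

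For even $d$, the hypercube itself decomposes into Hamilton cycles (see \cite{ABS90}), but spanning structures in $Q^d_p$ have proved harder to find. The threshold for connectivity is $p=1/2$ \cite{B77,ES79}, and Bollob\'as \cite{B90} showed that the same is true for perfect matchings. Some thirty years later, Condon, Espuny D\'iaz, Gir\~ao, K\"uhn, and Osthus \cite{CEGKO24} proved that, for every \emph{fixed} $k$, \whp{} the random hypercube process has a $k$-packing as soon as its minimum degree reaches $k$. For constant $p>1/2$, however, the minimum degree of $Q^d_p$ is typically linear in $d$. They asked whether $k$ may grow with $d$, and proposed the following approximate statement.

\begin{conjecture}[Conjecture 1.6 of \cite{CEGKO24}]\label{conj:CEGKO}
For all $p\in(1/2,1]$ and $\eta>0$, \whp{} $Q^d_p$ contains $(1/2-\eta)\delta(Q^d_p)$ edge-disjoint Hamilton cycles.
\end{conjecture}

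Later progress has concerned long cycles in the sparse regime. Anastos, Diskin, Erde, Kang, Krivelevich, and Lichev found a nearly spanning cycle when $pd$ is a large constant \cite{ADEKKL25}, and then cycles of all shorter even lengths \cite{ADEKKL25b}. Anastos \cite{A26} found cycles of linear length in the supercritical regime; see also \cite{CHS26} for a general approach to almost spanning cycles. The theorem of Brada\v{c} and Janzer \cite{BJ26} on Hamilton cycles in regular sublinear expanders needs larger degrees than the hypercube has. As far as we know, the result for fixed $k$ has remained the best one towards Conjecture~\ref{conj:CEGKO}.

We prove the conjecture, and determine the exact number of cycles.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, \whp{} the following holds for all $p\in[0,1-\eps]$ simultaneously: $Q^d_p$ has a $\delta(Q^d_p)$-packing. In particular, it contains $\lfloor\delta(Q^d_p)/2\rfloor$ edge-disjoint Hamilton cycles.
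\end{theorem}

If $\eps'$ is small in terms of $\eps$, then a union bound shows that \whp{} $\delta(Q^d_{1-\eps'})\ge(1-\eps)d$. So \whp, for all $k\le(1-\eps)d$ at once, the process has a $k$-packing as soon as its minimum degree reaches $k$. This also covers the case $p=1$ of Conjecture~\ref{conj:CEGKO}. We deduce Theorem~\ref{thm:main} from a more robust statement.

\begin{theorem}\label{thm:robust}
Fix $\eps>0$ and let $p=p(d)\in[\eps,1]$. With probability $1-o(1/d)$, the following holds for every graph $G$ with $Q^d_p\subseteq G\subseteq Q^d$ and every positive integer $k\le\min\{\delta(G),(p-\eps)d\}$. If any two vertices of degree less than $k+\eps d$ in $G$ are at distance more than $2000$ in $Q^d$, then $G$ has a $k$-packing.
\end{theorem}

\begin{rem}
Fix $p,\beta\in(0,1]$. It is asked in \cite[Section 1.4]{CEGKO24} whether \whp{} $H\cup Q^d_p$ is Hamiltonian for \emph{all} spanning subgraphs $H\subseteq Q^d$ with $\delta(H)\ge\beta d$ simultaneously. Theorem~\ref{thm:robust}, with $\eps=\min\{p,\beta\}/2$ and $k=\lfloor\eps d\rfloor$, shows that the answer is yes, even with $\Omega(d)$ edge-disjoint Hamilton cycles.
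\end{rem}

Our starting point is the strategy of \cite{ADEKKL25}: cover almost all vertices by paths of bounded length, merge these paths through a small random reservoir, and use many disjoint subcubes to push failure probabilities below $2^{-d}$. We run this strategy for $\Theta(d)$ cycles at once, and arrange that no vertex is lost. To this end, the paths come in parallel pairs, and the reservoir vertices lie \emph{on} the paths, in detours which can be short-cut. In place of the tree-growing process of \cite{ADEKKL25}, we decide in advance which ends are to be merged.

Several other ingredients have precedents. The nibble method, parallel copies of a structure in neighbouring subcubes, and a separate treatment of low-degree vertices all appear in \cite{CEGKO24}. Reservoirs that can be bypassed were used by Allen, B\"ottcher, Kohayakawa, and Person \cite{ABKP15}, and rotations are due to P\'osa \cite{P76}. We do not use the theorems of \cite{CEGKO24}, so we also obtain a short proof of their hitting time result.

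Our argument needs a typical degree to exceed the minimum degree by $\Omega(d)$, which fails when $p\to1$. We expect that this restriction is unnecessary.

\begin{conjecture}
Theorem~\ref{thm:main} also holds with $\eps=0$.
\end{conjecture}

The paper is organised as follows. Sections~\ref{sec:notation} and~\ref{sec:outline} contain notation and an outline, and Section~\ref{sec:prel} collects our tools. Theorem~\ref{thm:robust} is proved in Sections~\ref{sec:cover}--\ref{sec:stitch}, and Theorem~\ref{thm:main} is deduced at the end of Section~\ref{sec:stitch}.

\subsection{Notation}\label{sec:notation}

We write $[n]=\{1,\dots,n\}$, and logarithms are natural. We identify $V(Q^d)$ with $\mathbb F_2^d$ and denote the unit vectors by $e_1,\dots,e_d$. The edge $\{x,x+e_j\}$ has \emph{direction} $j$. The \emph{parity} of a vertex is the parity of its number of ones. Distances and balls always refer to the full hypercube, and a \emph{geodesic} is a shortest path in it. Implicit constants may depend on $\eps$, but asymptotic estimates are uniform in $p$ and in all vertices and colours involved. We do not optimise numerical constants.

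\subsection{Proof outline}\label{sec:outline}

We give each cycle to be constructed a \emph{colour}, and we allow cycles to contain temporary \emph{virtual} edges, each of which records a pair of path ends still to be merged. The directions are split into blocks of size about $\log^2d$. Each block serves its own colours, and each colour $c$ has two private directions $i_c$ and $a_c$ in its block. The steps are as follows.

\begin{enumerate}[1.]
\item In every subcube spanned by a block, and for every colour $c$ of that block, we cover almost all vertices by pairs of paths $P$ and $P+e_{i_c}$. The path ends and the uncovered vertices then come in adjacent pairs. The paths contain many removable edges of direction $a_c$, which form the reservoir (Section~\ref{sec:cover}).
\item We merge the paths of each colour into one Hamilton cycle, using virtual edges between nearby vertices. The virtual edges have density $o(1)$, whereas the reservoir has constant density (Section~\ref{sec:virtual}).
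\item Some vertices have low degree or an atypical neighbourhood, but every ball of bounded radius contains few of them. We move all virtual edges away from these vertices by rotations (Section~\ref{sec:rot}).
\item Every virtual edge can now be replaced by a short path through the reservoir in $\Omega(d^2)$ ways, and each of these conflicts with only $o(d^2)$ others. This lets us make all the replacements at once (Section~\ref{sec:stitch}).
\end{enumerate}

\section{Pre\-lim\-i\-nar\-ies}\label{sec:prel}

We use two standard forms of the Chernoff bound (see \cite[Chapter 2]{JLR00}).

\begin{lemma}\label{lem:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,b]$. Then $\PP(X\le\frac23\EE X)\le\exp(-\EE X/(18b))$, and $\PP(X\ge u)\le2^{-u/b}$ for every $u\ge6\EE X$.
\end{lemma}

We also need three known theorems. The first is Kahn's form of the Pippenger--Spencer theorem. The \emph{codegree} of two vertices of a hypergraph is the number of edges containing both.

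\begin{thm}[\cite{K96,PS89}]\label{thm:PS}
For every integer $s$ and every $\gamma>0$ there is $\beta>0$ with the following property. If a hypergraph has edges of size at most $s$, degrees at most $D$ and codegrees at most $\beta D$, where $D$ is sufficiently large, then its edges can be partitioned into at most $(1+\gamma)D$ matchings.
\end{thm}

\begin{thm}[Haxell \cite{H01}]\label{thm:haxell}
If the vertex set of a graph of maximum degree at most $\Delta$, where $\Delta\ge1$, is partitioned into parts of size at least $2\Delta$, then some independent set meets every part.
\end{thm}

\begin{thm}[Sekanina \cite{S60}]\label{thm:sekanina}
The vertices of any finite connected graph can be listed so that consecutive vertices are at distance at most three in that graph.
\end{thm}

\begin{definition}
A \emph{virtual $2$-factor} of a hypercube is a $2$-regular multigraph on its vertex set in which every edge joins vertices of opposite parity and is declared \emph{real} or \emph{virtual}. Real edges must be edges of the hypercube. The \emph{length} of an edge is the distance between its ends. A connected virtual $2$-factor is a \emph{virtual Hamilton cycle}.
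\end{definition}

\begin{lemma}\label{lem:merge}
Let $F$ be a virtual $2$-factor of $Q^K$ whose virtual edges have length one. Suppose that every cycle of $F$ contains a virtual edge, and that every vertex is within distance two of an end of a virtual edge. Then there is a virtual Hamilton cycle with the same real edges as $F$ whose virtual edges have length at most $43$.
\end{lemma}

\begin{proof}
Every vertex is within distance three of the even end of a virtual edge. Hence the graph on the virtual edges, in which two are adjacent when their even ends are within distance seven, is connected. By Theorem~\ref{thm:sekanina}, the virtual edges can be listed as $x_1y_1,\dots,x_Ny_N$, with $x_t$ even, so that $x_t$ and $x_{t+1}$ are always within distance $21$.

Go through the odd values of $t<N$, and then through the even ones. If the $t$-th and $(t+1)$-st virtual edges currently lie on different cycles, exchange their odd ends; this merges the two cycles. At the end, all the $x_t$ lie on one cycle, which is therefore spanning. Each odd end has moved at most twice, so every virtual edge is of the form $x_sy_t$ with $|s-t|\le2$, and has length at most $43$.
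\end{proof}

\section{Covering a subcube with short paths}\label{sec:cover}

Until the proof of Theorem~\ref{thm:robust} is complete, we fix $\eps$ and $p$ as in that theorem. Choose a constant $\alpha\le\eps/4$ such that $1/\alpha$ is an integer, and set
\[
q=p-3\alpha\ge\eps/4,\qquad \mu=\alpha^2,\qquad m=2/\mu .
\]
We generate the percolated hypercube by giving the edges independent \emph{labels}. An edge is \emph{main} with probability $q$, has each of the labels \emph{reserve}, \emph{tip} and \emph{base} with probability $\alpha$, and is absent otherwise.

In this section we work in a randomly labelled cube $Q^K$, and asymptotic notation refers to $K\to\infty$. There are $r=\lfloor q(K-2)/2\rfloor$ colours, and colour $c\in[r]$ owns the directions $i_c=2c-1$ and $a_c=2c$. A \emph{$c$-cell} is a two-dimensional subcube with directions $i_c$ and $a_c$. It is a \emph{tip cell} (respectively, a \emph{base cell}) if both of its edges of direction $a_c$ are labelled tip (respectively, base), and it is \emph{plain} otherwise. These three types have probabilities $\mu$, $\mu$ and $1-2\mu$.

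\begin{definition}
A \emph{U-turn of colour $c$} is a path $uu'v'v$ such that $uu'$ and $v'v$ are main edges, $u'v'$ is a tip edge of direction $a_c$, and $uv$ is a base edge of direction $a_c$. We call $u'v'$ its \emph{tip} and $uv$ its \emph{shortcut}.
\end{definition}

A cycle which traverses a U-turn can take the shortcut instead, and this frees the tip for use elsewhere. We now define the pieces of our cover.

\begin{definition}
Fix a positive integer $n$, and let $L=nm$ and $g=n(m-2)-1$. A \emph{$c$-ladder} is specified by a vertex $v_1$ whose $i_c$-th coordinate is zero and a list of $g$ distinct directions from $[K]\setminus\{i_c,a_c\}$. These determine a path $P=v_1\dots v_L$ as follows. For $0\le t<n$, the three steps from $v_{tm+1}$ to $v_{tm+4}$ have directions $b,a_c,b$, where $b$ is the next unused direction on the list. Every other step takes the next unused direction. The ladder is the union of $P$ and $P+e_{i_c}$. Its $2(L-1-n)$ edges not of direction $a_c$ are \emph{ordinary}.

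The ladder is \emph{valid} if its ordinary edges are main, the cell containing $v_{tm+1},v_{tm+4}$ is a base cell and the cell containing $v_{tm+2},v_{tm+3}$ is a tip cell for each $t$, and the other cells that it meets are plain.
\end{definition}

A ladder meets $n(m-2)$ distinct cells, so it is valid with probability
\[
\pi=q^{2(L-1-n)}\mu^{2n}(1-2\mu)^{n(m-4)} .
\]
A valid ladder contains $2n$ vertex-disjoint U-turns, whose tips cover all the tip cells that it meets.

\begin{lemma}\label{lem:ladders}
Fix $n$ and $\gamma>0$, and let $K$ be large. For each labelling one can choose a family of edge-disjoint valid ladders, in which ladders of the same colour are vertex-disjoint, so that the expected number of pairs $(c,z)$ with $z$ not on a chosen $c$-ladder is at most $3\gamma r2^K$.
\end{lemma}

\begin{proof}
Let $M=(1+o(1))K^g$ be the number of lists, so that there are $2^{K-1}M$ ladders of each colour. Put $D=LM\pi=\Theta(K^g)$. Counting all ladders, valid or not, we claim that each of the following numbers is $O(K^{g-1})$:
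\begin{enumerate}[(i)]
\item the number of $c$-ladders meeting two given distinct $c$-cells;
\item the number of $c$-ladders with a given ordinary edge;
\item the number of ladders, of any colour, with two given ordinary edges.
\end{enumerate}
Indeed, a ladder is determined by its colour, its list, and the position in it of any one given vertex. In (i) and (ii), some entry of the list is confined to $O(1)$ values. In (iii), if the two edges have different directions, then two entries are fixed, and there are at most $K$ colours. If they have the same direction, then they differ by $e_{i_c}$, $e_{a_c}$ or $e_{i_c}+e_{a_c}$. This determines $c$, and (ii) applies.

A \emph{$c$-unit} is a tip $c$-cell, a base $c$-cell, or the pair of ends of an edge of direction $i_c$ in a plain $c$-cell. The $c$-units partition $V(Q^K)$, and the vertex set of a valid $c$-ladder is a union of $c$-units. Let $\mathcal H$ be the hypergraph whose vertices are the main edges and the units, with units of different colours regarded as distinct. Each valid ladder gives a hyperedge, consisting of its units and its ordinary edges. Hyperedges have size at most $3L$, and degrees are always $O(K^g)$. No valid ladder contains two units from one cell, so (i)--(iii) show that codegrees are $O(K^{g-1})$.

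Fix $c$ and a vertex $z$, and condition on the type of the $c$-cell of $z$. For each $t\in[L]$, exactly $M$ ladders of colour $c$ have $z\in\{v_t,v_t+e_{i_c}\}$. Hence the expected degree of the $c$-unit containing $z$ is $2nM\pi/\mu$ if the cell is a tip or a base, and $n(m-4)M\pi/(1-2\mu)$ if it is plain. Both numbers equal $D$. Given that $z$ has this type, two $c$-ladders through $z$ are valid independently unless they share a second cell or an ordinary edge. By (i) and (ii), the variance of the degree is $O(K^{2g-1})$.

Now fix an edge $f$ and condition on it being main. By symmetry, $f$ is an ordinary edge of at most $2LM/(K-2)$ ladders of each colour. Its expected degree is thus at most
\[
r\cdot\frac{2LM}{K-2}\cdot\frac{\pi}{q}\le D .
\]
The validity of a $c$-ladder depends on $O(1)$ labels, namely those of its ordinary edges and of the edges of direction $a_c$ in its cells. Given an edge $f'\ne f$, only $O(K^{g-1})$ ladders with ordinary edge $f$ depend on the label of $f'$. Indeed, either $f'$ is ordinary and (iii) applies, or the direction of $f'$ determines the colour and (ii) applies. So the variance is again $O(K^{2g-1})$.

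By Chebyshev's inequality, the expected number of vertices of $\mathcal H$ of degree greater than $(1+\gamma)D$ is $o(K2^K)$. Delete all hyperedges containing such a vertex. In expectation, this removes $o(K2^KD)$ of the $r2^{K-1}D/L$ hyperedges. By Theorem~\ref{thm:PS}, a largest matching in what remains has expected size at least $(1-o(1))r2^{K-1}/((1+\gamma)^2L)$. Each ladder has $2L$ vertices, which gives the stated bound.

The ladders of the matching share no unit and no ordinary edge. Their other edges are tip edges in directions private to their colours, so the ladders are edge-disjoint.
\end{proof}

\section{Merging paths via virtual edges}\label{sec:virtual}

\subsection{Merging inside a subcube}

Suppose that, for each colour $c$, we have a virtual Hamilton cycle of $Q^K$, a family $\cU_c$ of vertex-disjoint U-turns of colour $c$ made of its real edges, and a geodesic between the ends of each of its virtual edges. We measure the quality of this structure as follows.
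\begin{itemize}
\item A vertex is \emph{$c$-defective} if it is an end of a virtual edge of colour $c$, or if it lies in a tip $c$-cell but not on the tip of a U-turn in $\cU_c$.
\item For a vertex $z$, let $Y_c(z)$ be the number of virtual edges of colour $c$ whose geodesic meets $\{z,z+e_{a_c}\}$.
\item For an edge $f$, let $Y(f)$ be the number of virtual edges, of any colour $c$, whose geodesic contains $f$ or $f+e_{a_c}$.
\end{itemize}

\begin{proposition}\label{prop:subcube}
For every $\lambda>0$ and all $K\ge K_0(\eps,\lambda)$, such a structure can be built from the random labelling of $Q^K$ and independent extra randomness so that the following hold.
\begin{enumerate}[label=\upshape\textbf{A\arabic*}]
\item\label{A1} Real edges are labelled main or tip, and no edge is real in two colours. Virtual edges have length at most $43$.
\item\label{A2} For all $c$ and $z$, the vertex $z$ is $c$-defective with probability at most $\lambda$.
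\item\label{A3} For all $c$, $z$ and $f$, we have $\EE Y_c(z)\le\lambda$ and $\EE Y(f)\le\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the ladders from Lemma~\ref{lem:ladders}, declare their edges real, and let $\cU_c$ consist of the U-turns in the $c$-ladders. Close each $c$-ladder into a cycle with two virtual edges of direction $i_c$. The vertices on no $c$-ladder come in pairs $\{z,z+e_{i_c}\}$, and we join each pair by two parallel virtual edges. This gives a virtual $2$-factor of colour $c$.

Next, take a maximal set of vertices at pairwise distances at least three. It has at most $2^K/(K+1)$ elements, and every vertex is within distance two of it. At each of its vertices, and in each colour, declare one incident edge virtual, and discard any U-turn containing this edge. Now apply Lemma~\ref{lem:merge} in each colour, and choose the geodesics arbitrarily. Then \ref{A1} holds.

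Put $\theta=1/L+3\gamma+1/K$. The expected total number of virtual edges is at most $\theta r2^K$. Consequently, the expected number of pairs $(c,z)$ with $z$ being $c$-defective is at most $4\theta r2^K$, and each of $\sum_{c,z}\EE Y_c(z)$ and $\sum_f\EE Y(f)$ is at most $88\theta r2^K$.

It remains to symmetrise. Let $\Gamma$ be the group of automorphisms of $Q^K$ generated by the translations, the permutations of the $r$ ordered pairs of directions $(i_c,a_c)$, and the permutations of the other $K-2r$ directions. It acts on the colours in the natural way. Apply a uniformly random element of $\Gamma$ to the labelling, carry out the construction, and map the result back. The labelling has a $\Gamma$-invariant distribution, so the same is now true of the labelling together with the structure.

The group $\Gamma$ is transitive on the pairs $(c,z)$. Each of its orbits on the edges has size $\Omega(K2^K)$, since $r=\Omega(K)$ and $K-2r\ge3\alpha K$. Thus all the quantities in \ref{A2} and \ref{A3} are $O(\theta)$, with a constant depending only on $\eps$. It suffices to take $n$ large and $\gamma$ small.
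\end{proof}

\subsection{Merging across the hypercube}

From now on, we fix
\[
K=\lceil\log^2d\rceil,\qquad T=\lceil\log^4d\rceil,
\]
and a function $\lambda=\lambda(d)\ge1/\log d$ which tends to zero so slowly that $K\ge K_0(\eps,\lambda)$. Choose $\lfloor d/K\rfloor$ disjoint \emph{blocks} of $K$ directions in $[d]$. A \emph{fibre} of a block is a $K$-dimensional subcube with the directions of that block. Distinct fibres, of the same block or of different blocks, are edge-disjoint.

Give each block its own $r$ colours. We write $B(c)$ for the block of colour $c$, and $i_c,a_c\in B(c)$ for its private directions. Apply Proposition~\ref{prop:subcube} independently in every fibre, and let $\cU_c$ now denote the set of all U-turns of colour $c$ so obtained. The virtual edges constructed in the fibres are called \emph{old}. The notions of defective vertices, $Y_c(z)$ and $Y(f)$ always refer to this initial structure.

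For a colour $c$ and a vertex $x$, let
\[
J_c(x)=\{j\notin B(c):\ \{x,x+e_j\}\text{ is a reserve edge and }x+e_j\text{ lies in a tip $c$-cell}\}.
\]
Call $x$ \emph{irregular} if $|J_c(x)|<\alpha^3d/2$ for some $c$, or if $x$ is an end of an old virtual edge in more than $\sqrt\lambda\,d$ colours. We also define the paths which will eventually replace virtual edges.

\begin{definition}\label{def:route}
Let $c$ be a colour, write $a=a_c$, and let $x$ be a vertex. Let $h_1,\dots,h_\ell$ be distinct directions other than $a$, where $0\le\ell\le300$, and let $j,j'$ be distinct directions outside $B(c)\cup\{h_1,\dots,h_\ell\}$. The \emph{route} with these parameters is the path which starts at $x$ and has direction sequence
\[
j,\ a,\ j',\ a,\ h_1,\ a,\ h_2,\ a,\ \dots,\ h_\ell,\ a,\ j,\ a,\ j'.
\]
Its $\ell+3$ edges of direction $a$ are \emph{crossings}, and its other $\ell+4$ edges are \emph{links}. All crossings and links apart from the first and the last of each kind are \emph{inner}. The route is \emph{open} if its inner links are reserve edges and its inner crossings lie in tip $c$-cells.
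\end{definition}

Write $x_t=x+e_{h_1}+\dots+e_{h_t}$. The inner crossings are the edges of direction $a$ at the vertices $x_t+e_j+e_{j'}$, for $0\le t\le\ell$. A route has an odd number of edges, so it ends at whichever of $x_\ell$ and $x_\ell+e_a$ has parity opposite to $x$.

\begin{lemma}\label{lem:typical}
With probability $1-o(1/d)$, all of the following hold.
\begin{enumerate}[label=\upshape\textbf{B\arabic*}]
\item\label{B1} For each colour $c$, every vertex has $o(d)$ neighbours that are $c$-defective.
\item\label{B2} For every block $B$, colour $c$ of $B$, vertex $z$, and edge $f$ with direction in $B$, the sums $\sum Y_c(z+e_j+e_{j'})$ and $\sum Y(f+e_j+e_{j'})$ over all pairs $\{j,j'\}\subseteq[d]\setminus B$ are $o(d^2)$.
\item\label{B3} Every ball of radius $1000$ contains at most $5T$ irregular vertices.
\item\label{B4} Let $c,x,h_1,\dots,h_\ell$ be as in Definition~\ref{def:route}, and let $J,J'$ be disjoint sets of at least $\alpha^3d/5$ directions outside $B(c)\cup\{h_1,\dots,h_\ell\}$. Then at least $\alpha^{1000}d^2$ of the routes with $(j,j')\in J\times J'$ are open.
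\end{enumerate}
\end{lemma}

\begin{proof}
All but $K$ of the neighbours of a vertex lie in distinct fibres of $B(c)$. By \ref{A2}, the probability that at least $u$ of these are $c$-defective is at most $2^d\lambda^u$. Taking $u=d/\sqrt{\log(1/\lambda)}=o(d)$ makes this $\exp(-\omega(d))$, and a union bound gives \ref{B1}.

The terms of each sum in \ref{B2} come from distinct fibres, so they are independent. Each has mean at most $\lambda$ by \ref{A3}, and is at most $K^{O(1)}$ by \ref{A1}. By Lemma~\ref{lem:chernoff}, the sum exceeds $6\lambda d^2$ with probability $\exp(-\omega(d))$. This gives \ref{B2}.

For \ref{B3}, consider distinct vertices $z_1,\dots,z_T$ in a ball of radius $1000$. Let $I$ be the set of the at most $1000T$ coordinates in which one of them differs from the centre. There are $\exp(O(d))$ ways to choose the ball, the vertices, and a colour $c_t$ for each $z_t$.

Suppose first that the ball has $4T$ vertices which are irregular for the first reason. A cell has four vertices, so we can choose $z_t$ and $c_t$ with $|J_{c_t}(z_t)|<\alpha^3d/2$ such that the pairs ($c_t$, the $c_t$-cell of $z_t$) are distinct. All but $o(d)$ directions $j$ lie outside $I\cup B(c_1)\cup\dots\cup B(c_T)$. For such $j$, the event $j\in J_{c_t}(z_t)$ has probability $\alpha^3$ and is determined by three edges. These triples of edges are disjoint for distinct pairs $(t,j)$. By Lemma~\ref{lem:chernoff}, the probability that all $T$ sets are so small is $\exp(-\Omega(dT))$.

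Suppose next that $z_1,\dots,z_T$ are irregular for the second reason. The blocks meeting $I$ account for only $O(TK)$ colours. For the other blocks, the fibres through $z_1,\dots,z_T$ are all distinct. Count the pairs $(t,c)$, with $c$ a colour of such a block, for which $z_t$ is $c$-defective. This count is at least $\sqrt\lambda\,dT/2$. On the other hand, it is a sum of independent variables with values in $[0,K]$, and its mean is at most $\lambda dT$. So this case has probability at most $2^{-\sqrt\lambda\,dT/(2K)}=\exp(-\omega(d))$. A union bound over both cases gives \ref{B3}.

Finally, a route is open with probability at least $\alpha^{3\ell+4}\ge\alpha^{904}$. Every edge on which this event depends has an end whose difference from $x$, restricted to $J\cup J'$, is $e_j+e_{j'}$; at its other end, this difference is supported in $\{j,j'\}$. Hence these events are independent for distinct $(j,j')\in J\times J'$. By Lemma~\ref{lem:chernoff}, a given instance of \ref{B4} fails with probability $\exp(-\Omega(d^2))$, and there are $\exp(O(d))$ instances.
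\end{proof}

The rest of the argument is deterministic. Fix an outcome satisfying \ref{B1}--\ref{B4}, and let $G$ and $k$ be as in Theorem~\ref{thm:robust}. The number of colours is $(q/2-o(1))d\ge\lceil k/2\rceil$. We assume for now that $k$ is even, and keep only $k/2$ of the colours. Odd $k$ is treated in Section~\ref{sec:stitch}.

For each colour $c$, order the fibres of $B(c)$ along a Hamilton path of $Q^{d-K}$. Two consecutive fibres are joined by $2^K$ edges of $Q^d$, and we select one of these as a \emph{joint}. Over all colours, each candidate is within distance $2000$ of only $d^{O(1)}$ other candidates, and $2^K=d^{\omega(1)}$. By Theorem~\ref{thm:haxell}, we can therefore select the joints so that any two are at distance more than $2000$.

At a joint $z\tilde z$ of colour $c$, delete an edge $zw$ and an edge $\tilde z\tilde w$ from the cycles of colour $c$ in the two fibres, and insert the virtual edges $z\tilde z$ and $w\tilde w$. We call this a \emph{modification} with \emph{centre} $z$, and say that it \emph{touches} $z,\tilde z,w,\tilde w$. After all these modifications, colour $c$ forms a virtual Hamilton cycle $C_c$ of $Q^d$ whose virtual edges have length at most $87$.

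\section{Clearing bad vertices via rotations}\label{sec:rot}

Call a vertex \emph{tight} if its degree in $G$ is less than $k+\eps d$, and \emph{bad} if it is tight or irregular. By \ref{B3} and the assumption on $G$, every ball of radius $1000$ contains at most $5T+1$ bad vertices. An edge of $G$ is \emph{free} if it is not currently a real edge of any $C_c$. The cycles have total degree $k\le\delta(G)$ at each vertex. Thus there is a free edge at every end of a virtual edge, and there are at least $\eps d$ free edges at every vertex that is not tight.

Let $xy$ be a virtual edge of $C_c$ and let $xx'$ be a free edge. The \emph{rotation} at $x$ along $xx'$ is the following modification, with centre $x$. If $xx'$ is already a virtual edge of $C_c$, we declare it real. Otherwise, let $x''\ne x$ be the predecessor of $x'$ on the Hamilton path $C_c-xy$ from $x$ to $y$. We replace $xy$ and $x'x''$ by the real edge $xx'$ and the virtual edge $x''y$. The rotation touches the at most four vertices involved.

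The result is again a virtual Hamilton cycle, with one virtual edge fewer at $x$. The only vertex at which the number of virtual edges can increase is $x''$, and this happens only if $x'x''$ was real.

Virtual edges created by modifications are \emph{new}. A U-turn in $\cU_c$ is \emph{intact} if none of its vertices is bad or has been touched by a modification of colour $c$.

\begin{proposition}\label{prop:rot}
By rotations at bad vertices, we can ensure the following.
\begin{enumerate}[label=\upshape\textbf{C\arabic*}]
\item\label{C1} The real edges of the cycles $C_c$ are distinct edges of $G$. Each of them is labelled main or tip, or has a bad end.
\item\label{C2} Virtual edges have length at most $300$ and have no bad ends. Every vertex is an end of $o(d)$ virtual edges in total.
\item\label{C3} For each colour $c$, every ball of radius $600$ meets $O(T)$ new virtual edges of $C_c$ and $O(T)$ U-turns in $\cU_c$ that are not intact.
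\end{enumerate}
\end{proposition}

\begin{proof}
We treat the bad vertices one at a time, starting with the tight ones. When treating $x$, we rotate at $x$ until no virtual edge is incident to it. This takes at most two rotations in each colour. Since rotations use free edges at bad vertices, \ref{C1} is maintained.

At a tight vertex we use arbitrary free edges. In a given colour, the first rotation creates a virtual edge of length at most $87+1+87=175$, and the second creates one of length at most $87+1+175=263$. Tight vertices are more than $2000$ apart, so rotations at different tight vertices do not interact.

At a bad vertex $x$ that is not tight, we rotate in colour $c$ along a free edge $xx'$ such that
\begin{itemize}
\item $x'$ is not an end of a virtual edge of $C_c$, and
\item $x'$ is not bad and has no bad neighbour other than $x$.
\end{itemize}
Then $x'x''$ is real and $x''$ is not bad. So the rotation moves one end of a virtual edge by distance two, to a vertex from which it never moves again. It follows that lengths never exceed $267$, and that a vertex which has been treated receives no further virtual edges.

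In particular, each modification touches only vertices within distance $300$ of its centre. For each colour, a ball of radius $1000$ contains the centres of $O(T)$ modifications. The U-turns in $\cU_c$ are vertex-disjoint, so \ref{C3} holds throughout the process. This also shows that a suitable $x'$ always exists. Of the at least $\eps d$ free edges at $x$, the first condition excludes $o(d)$, by \ref{B1} and \ref{C3}. The second excludes $O(T)$, since two vertices have at most two common neighbours.

Finally, let $z$ be a vertex that is not bad. It starts with at most $2\sqrt\lambda\,d$ virtual edges and gains at most one from a joint. It gains one in a rotation at $x$ along $xx'$ only if $x'$ is a common neighbour of $x$ and $z$. While $x$ is being treated, no real edge at $x$ is deleted, so each edge $xx'$ is used at most once. Hence $z$ gains $O(T)$ virtual edges in total, which proves \ref{C2}.
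\end{proof}

\section{Stitching the paths together through the reservoir}\label{sec:stitch}

Fix cycles $C_c$ as in Proposition~\ref{prop:rot}. Orient each virtual edge $xy$ of $C_c$ and fix a geodesic from $x$ to $y$, keeping the geodesic chosen earlier if $xy$ is old. Let $h_1,\dots,h_\ell$ be the directions of this geodesic other than $a_c$, in order. Since $x$ and $y$ have opposite parity, every route with parameters $c,x,h_1,\dots,h_\ell$ ends at $y$. We call these the \emph{routes of $xy$}. Such a route is \emph{usable} if all its links are reserve edges and all its crossings are tips of intact U-turns in $\cU_c$.

\begin{lemma}\label{lem:many}
Every virtual edge has at least $\alpha^{1000}d^2/2$ usable routes.
\end{lemma}

\begin{proof}
Let $xy$ be a virtual edge of $C_c$. Call a vertex \emph{spoilt} if it is $c$-defective or lies on a U-turn in $\cU_c$ that is not intact. By \ref{B1} and \ref{C3}, every vertex has $o(d)$ spoilt neighbours. If a vertex of a tip $c$-cell is not spoilt, then the edge of direction $a_c$ at this vertex is the tip of an intact U-turn.

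By \ref{C2}, neither $x$ nor $y$ is irregular. We can therefore choose disjoint sets $J\subseteq J_c(x)$ and $J'\subseteq J_c(y)$, of size at least $\alpha^3d/5$ and avoiding $h_1,\dots,h_\ell$, such that no $x+e_j$ with $j\in J$ and no $y+e_{j'}$ with $j'\in J'$ is spoilt. For $(j,j')\in J\times J'$, the first and last links and crossings of the route are then as required.

By \ref{B4}, at least $\alpha^{1000}d^2$ of these routes are open. An open one is usable unless $x_t+e_j+e_{j'}$ is spoilt for some $t$. For each $t$ and $j$, this excludes $o(d)$ values of $j'$, so it excludes $o(d^2)$ routes in all.
\end{proof}

\begin{lemma}\label{lem:few}
Among all routes of all virtual edges, every edge $f$ of $Q^d$ is a crossing of $o(d^2)$ routes and a link of $o(d^2)$ routes.
\end{lemma}

\begin{proof}
By \ref{B1} and \ref{C3},
\begin{equation}\label{eq:ends}
\text{for all $c$ and $z$, only $o(d)$ virtual edges of $C_c$ have an end adjacent to $z$.}
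\end{equation}
A route of $xy$ stays within distance $304$ of $x$. So, by \ref{C3}, only $O(T)$ new virtual edges of each colour have a route through $f$. We go through the possible roles of $f$.

\emph{First or last crossing.} The direction of $f$ determines the colour, and an end of the virtual edge is adjacent to an end of $f$. By \eqref{eq:ends}, there are $o(d)$ choices for the virtual edge. Each gives $O(d)$ routes, since $f$ determines one of $j$ and $j'$.

\emph{Inner crossing.} Again the colour $c$ is determined. Let $z$ be an end of $f$. The geodesic of the virtual edge meets $\{z,z+e_{a_c}\}+e_j+e_{j'}$. Old virtual edges therefore contribute at most $2\sum_{\{j,j'\}}Y_c(z+e_j+e_{j'})=o(d^2)$ routes, by \ref{B2}. Each new virtual edge contributes $O(1)$ routes, so together they contribute $O(T)$.

\emph{First or last link.} The virtual edge has an end in $f$. By \ref{C2}, there are $o(d)$ such virtual edges, and each gives $O(d)$ routes.

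\emph{Second or penultimate link.} The second link of a route of colour $c$ starts at $x+e_j+e_{a_c}$ and has direction $j'$. The penultimate link ends at $y+e_{j'}+e_{a_c}$ and has direction $j$. In both cases, an end of the virtual edge is adjacent to $z+e_{a_c}$ for some $z\in f$, and the virtual edge together with $z$ leaves $O(1)$ choices for the route. Summing \eqref{eq:ends} over the at most $d$ colours gives $o(d^2)$ routes.

\emph{Any other link.} Here $f$ has some direction $h_t$, and the geodesic contains $f+e_j+e_{j'}$ or its translate by $e_{a_c}$. If the virtual edge is old, then $h_t\in B(c)$, so the block is determined by $f$. Old virtual edges thus contribute at most $2\sum_{\{j,j'\}}Y(f+e_j+e_{j'})=o(d^2)$ routes, by \ref{B2}. The $O(Td)$ relevant new virtual edges contribute $O(1)$ routes each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Suppose first that $k$ is even. Form a graph whose vertices are the usable routes, with one part for each virtual edge of each colour. Two routes from different parts are adjacent if they share an edge of $Q^d$. A route has $O(1)$ edges, so the maximum degree is $o(d^2)$ by Lemma~\ref{lem:few}. Every part has size $\Omega(d^2)$ by Lemma~\ref{lem:many}. By Theorem~\ref{thm:haxell}, we can choose a usable route for every virtual edge so that the chosen routes are edge-disjoint.

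Fix a colour $c$. For every crossing of a chosen route of this colour, replace the corresponding U-turn in $C_c$ by its shortcut. Then replace each virtual edge of $C_c$ by its route. The U-turns in $\cU_c$ are vertex-disjoint, so the vertices removed in the first step are exactly the internal vertices of the routes, and each is inserted once. The result is a Hamilton cycle of $G$.

These cycles are edge-disjoint. Indeed, the only edges we have added are shortcuts and links. They are labelled base or reserve and have no bad ends, so by \ref{C1} none of them was real in any colour. The links are distinct by our choice of routes, and shortcuts of different colours have different directions.

If $k$ is odd, we keep $(k+1)/2$ colours. After inserting the joints, we replace the last cycle $C_c$ by a perfect matching $M_c$ of real and virtual edges, consisting of every second edge of $C_c$. For each U-turn $uu'v'v$ in $\cU_c$ untouched by the joints, $M_c$ contains either $u'v'$, or both $uu'$ and $v'v$. In the latter case, we replace these two edges by the real edges $uv$ and $u'v'$. Now $M_c$ contains the tips of all these U-turns, and the total degree at each vertex is $k$. The base edges just added have direction $a_c$, so they are not shortcuts of any other colour.

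The rest of the proof needs only two changes for this colour. In a rotation, $x''$ is the partner of $x'$ in $M_c$. In the last step no shortcuts are used: we delete each virtual edge and the crossings of its route from $M_c$, and add the links. Both operations preserve a perfect matching, and the counting in Sections~\ref{sec:rot} and~\ref{sec:stitch} is unchanged.
\end{proof}

It remains to show that the low-degree vertices in the process satisfy the assumptions of Theorem~\ref{thm:robust}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps<1/2$. The degrees of the $2^{d-1}$ even vertices are independent, so \whp{} $Q^d_{0.49}$ has an isolated vertex, and there is nothing to prove for $p\le0.49$. Cover $[0.49,1-\eps]$ by at most $d$ intervals $[p_0,p_0+1/d]$ with $p_0\in[0.49,1-\eps]$. It suffices to treat each interval with failure probability $o(1/d)$.

Choose a constant $\eta\in(0,0.1)$ so small that $s=\lceil\eta d\rceil+1$ satisfies $\binom ds\eps^{-s}\le2^{0.1d}$ for large $d$. Let $X\sim\mathrm{Bin}(d,p_0)$, and let $t$ be the least integer with $\PP(X\le t)\ge2^{-0.6d}$. Since
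\[
\PP(X\le s)\le(s+1)\binom ds\eps^{-s}\,0.51^d<2^{-0.6d},
\]
we have $t>s$. Moreover, $t$ is at most the mode of $X$. Hence $t\le p_0d+1$ and $\PP(X=t)\ge2^{-0.6d}/(d+1)$. Using $\binom dt\le\binom d{t-s}\binom ds$, we obtain
\[
\PP(X=t-s)\ge\PP(X=t)\,\eps^s\binom ds^{-1}\ge\frac{2^{-0.7d}}{d+1}.
\]
Replacing $p_0$ by $p_0+1/d$ multiplies this probability by at least $(1-1/(\eps d))^d=\Omega(1)$. Considering the even vertices again, we see that with probability $1-o(1/d)$,
\begin{equation}\label{eq:delta}
\delta(Q^d_{p_0+1/d})\le t-s\le(p_0-\eta)d .
\end{equation}

Two vertices share at most one edge, so the probability that both have degree less than $t$ in $Q^d_{p_0}$ is at most $\eps^{-2}\PP(X<t)^2\le\eps^{-2}2^{-1.2d}$. There are $2^dd^{O(1)}$ pairs of vertices within distance $2000$. Thus, with probability $1-o(1/d)$, any two vertices of degree less than $t$ in $Q^d_{p_0}$ are more than $2000$ apart.

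Assume these two events, together with the conclusion of Theorem~\ref{thm:robust} for $p_0$ and with $\eta$ in place of $\eps$. Let $p\in[p_0,p_0+1/d]$, $G=Q^d_p$ and $k=\delta(G)$. By \eqref{eq:delta}, we have $k\le(p_0-\eta)d$ and $k+\eta d<t$. So every vertex of degree less than $k+\eta d$ in $G$ has degree less than $t$ in $Q^d_{p_0}$, and any two such vertices are more than $2000$ apart. Hence $G$ has a $k$-packing.
\end{proof}

\end{document}
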